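\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Qb}{{\mathbb Q}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\sM}{{\mathscr M}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\id}{{\rm id}}
\newcommand{\act}{\curvearrowright}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Superrigidity of tame actions]{Superrigidity of tame actions for lattices in products of locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
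Let $\Gamma$ be an irreducible lattice in a product $G_1\times G_2$ of arbitrary locally compact second countable groups. We show that, up to almost one-to-one extensions, every tame minimal strongly proximal action of $\Gamma$ is the product of a continuous action of $G_1$ and a continuous action of $G_2$. When the factors have no nontrivial continuous homomorphisms to compact groups, we obtain a rigidity theorem for all tame minimal actions of $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction} \label{S-introduction}

Let a countable group $\Gamma$ act by homeomorphisms on a compact metric space $X$. The action is {\it tame} \cite{Glasner06} if no $\Gamma$-orbit in $C(X)$ contains a sequence equivalent to the standard basis of $\ell^1$. By Rosenthal's theorem \cite{Rosenthal}, this holds exactly when every sequence in $\Gamma$ has a subsequence converging pointwise on $X$. Null actions and convergence actions are tame \cite{KL07}, and so are actions on the circle and projective actions over local fields.

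Write $\sM(X)$ for the space of Borel probability measures on $X$. The action is {\it strongly proximal} if every orbit closure in $\sM(X)$ contains a point mass. A minimal strongly proximal action is called a {\it boundary}. A factor map between minimal actions is {\it almost one-to-one} if some fiber is a singleton. We call two minimal actions {\it almost conjugate} if they have a common almost one-to-one extension.

Glasner's structure theorem \cite{Glasner18} provides, for each tame minimal action $\Gamma\act X$, factor maps between minimal actions
$$ X\longleftarrow X^*\overset{\iota}{\longrightarrow} Z\overset{\sigma}{\longrightarrow} Y^*\overset{\theta}{\longrightarrow} Y, $$
where $\iota$ and $\theta$ are almost one-to-one, $\sigma$ is isometric, and $Y$ is a tame boundary. The passage from $Y$ to $Y^*$ repairs a possible lack of openness. Li and Rong \cite{LR} showed that such a lack of openness does occur, for null actions of free groups.

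For amenable $\Gamma$ the space $Y$ is a point, and the theorem identifies $Z$ as a homogeneous space of a compact group. For nonamenable $\Gamma$ it identifies neither $Y$ nor $\sigma$. Free groups leave little hope for a general answer, since every dense homomorphism to $\SL_2(\Rb)^n$ gives a tame boundary. This suggests the following problem.

\begin{problem} \label{P-main}
For which nonamenable groups can one determine the tame boundaries, and the tame minimal actions lying above them?
\end{problem}

We address this problem for irreducible lattices in products. Let $G=G_1\times G_2$, where $G_1$ and $G_2$ are locally compact second countable groups. A lattice $\Gamma$ in $G$ is {\it irreducible} if its projections to $G_1$ and $G_2$ are dense. We assume neither linearity, nor compact generation, nor cocompactness.

Our main theorem needs only one consequence of tameness. An action is {\it multi-sensitive} \cite{Moothathu, HKZ} if there is an $\varepsilon>0$ such that, for any finitely many nonempty open sets $O_1, \dots, O_r$, some group element $\gamma$ satisfies $\diam(\gamma O_j)>\varepsilon$ for all $j$. Tame actions are not multi-sensitive (Lemma~\ref{L-tame}).

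\begin{theorem} \label{T-main}
Let $\Gamma$ be an irreducible lattice in $G_1\times G_2$. Let $\Gamma\act Y$ be a boundary which is tame, or more generally not multi-sensitive. Then there are continuous boundary actions $G_1\act Y_1$ and $G_2\act Y_2$ such that $\Gamma\act Y$ is almost conjugate to $\Gamma\act Y_1\times Y_2$.
\end{theorem}

In the classical examples one gets a factor map onto a homogeneous space.

\begin{corollary} \label{C-homogeneous}
In Theorem~\ref{T-main}, assume that each $G_i$ has a closed cocompact amenable subgroup $P_i$. Then $Y$ is an almost one-to-one extension of $G_1/Q_1\times G_2/Q_2$ for some closed subgroups $Q_i\supseteq P_i$.
\end{corollary}

For instance, let $\Gamma$ be one of the finitely presented simple groups of Burger and Mozes \cite{BM}, acting on a product of trees $T_1\times T_2$. Then every nontrivial tame boundary of $\Gamma$ is an almost one-to-one extension of $\partial T_1$, $\partial T_2$ or $\partial T_1\times \partial T_2$. Similarly, for a global field $k$ and $d\ge 2$, every tame boundary of the discrete group $\SL_d(k)$ is an almost one-to-one extension of a product of flag varieties over the completions of $k$. See Remark~\ref{R-examples}.

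We also obtain a superrigidity theorem for commensurators.

\begin{corollary} \label{C-commensurator}
Let $\Lambda$ be a lattice in a locally compact second countable group $G_1$, and let $\Gamma\supseteq \Lambda$ be a countable dense subgroup of $G_1$ commensurating $\Lambda$. Every tame action of $\Gamma$ whose restriction to $\Lambda$ is a boundary is almost conjugate to the restriction of a continuous action of $G_1$.
\end{corollary}

Our second theorem says that the isometric extension is rigid as well. Here $G$ has to be enlarged by a compact group, as the profinite actions of $\Gamma$ already show.

\begin{theorem} \label{T-minimal}
Let $\Gamma$ be an irreducible lattice in $G=G_1\times G_2$, and assume that every continuous homomorphism from $G$ to a compact group is trivial. Let $\Gamma\act X$ be tame and minimal. Then there are a locally compact second countable group $H$, a continuous surjective homomorphism $H\to G$ with compact kernel, a homomorphism $\Gamma\to H$ lifting the inclusion $\Gamma\to G$, and a continuous action $H\act Z'$ such that:
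\begin{enumerate}
\item $\Gamma\act Z'$ is minimal, and $X$ is a factor of an almost one-to-one extension of it;
\item a compact group $L$ acts continuously on $Z'$, commuting with $H$, and $\Gamma\act Z'/L$ is a boundary.
\end{enumerate}
\end{theorem}

Superrigidity for lattices and commensurators originates with Margulis \cite{Margulis}. For lattices in general products it is known, under various hypotheses, for actions on trees \cite{Shalom}, on CAT(0) spaces \cite{Monod} and on the circle \cite{BFS}, and for convergence actions \cite{BF}; see also \cite{BCFS} for hyperbolic spaces. These theorems use the geometry of the target, and in return they extend the action itself. Here the target has no structure beyond its topology, and almost one-to-one modifications cannot be avoided (Remark~\ref{R-split}). The closest earlier results are the factor theorem of Bader and Shalom \cite{BS}, which describes measurable quotients of the Poisson boundary, and the topological factor theorems of Dani \cite{Dani} and Houdayer and Le Bars \cite{HLB}. The latter two start from a continuous quotient of a given $G$-space. In Theorem~\ref{T-main} no topological relation between $Y$ and $G$ is given, and the $G$-space has to be constructed.

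The proof combines two facts. First, with respect to a suitable measure on $Y$, the translates of a continuous function are uniformly Riemann integrable. This is a counterpart for boundaries of the regularity theorem of Fuhrmann, Glasner, J\"ager and Oertel \cite{FGJO}. Second, as in the factor theorems of Margulis and Bader--Shalom, freezing one variable of a function on the Poisson boundary of $G$ produces a limit of its $\Gamma$-translates. Uniform Riemann integrability survives such limits, and this carries the measurable product structure back to the topology of $Y$.

Sections~\ref{S-oscillation} and \ref{S-Poisson} establish these two facts. We prove Theorem~\ref{T-main} in Section~\ref{S-boundary}, its corollaries in Section~\ref{S-homogeneous}, and Theorem~\ref{T-minimal} in Section~\ref{S-minimal}.

Topological actions are always on compact metrizable spaces, with metrics denoted by $d$. Function algebras are real, unital and norm closed. For a probability space $\Omega$, we write $L^0(\Omega, X)$ for the space of classes of measurable maps $\Omega\to X$, with the topology of convergence in measure.

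\section{Oscillation} \label{S-oscillation}

Here we attach a large function algebra to an action which is not multi-sensitive. Its subalgebras will supply the almost conjugate actions.

A subset $\cF$ of a function algebra $\cA$ is {\it order dense} if for every nonzero $h\ge 0$ in $\cA$ there is a nonzero $u\in \cF$ with $0\le u\le h$. We use the following standard facts about a factor map $W\to X$ with $X$ minimal. The algebra $C(X)$ is order dense in $C(W)$ if and only if every nonempty open subset of $W$ contains a fiber, if and only if $W$ is minimal and the map is almost one-to-one. In that case, if $X$ is a boundary then so is $W$.

\begin{lemma} \label{L-tame}
A tame action $\Gamma\act Z$ is not multi-sensitive.
\end{lemma}
\begin{proof}
Let $O_1, O_2, \dots$ be a base of nonempty open sets. If the action is multi-sensitive, there are $\varepsilon>0$ and $\gamma_n\in \Gamma$ with $\diam(\gamma_nO_j)>\varepsilon$ for all $j\le n$. We may assume that $(\gamma_n)$ converges pointwise. By the Baire theorem, for some $k$ the closed set
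$$\{z\in Z: d(\gamma_nz, \gamma_kz)\le \varepsilon/3 \text{ for all } n\ge k\}$$
has nonempty interior. It then contains some $O_j$ with $\diam(\gamma_kO_j)\le \varepsilon/3$. Thus $\diam(\gamma_nO_j)\le \varepsilon$ for all $n\ge k$, a contradiction.
\end{proof}

A quasi-invariant probability measure $m$ is {\it contractive}, or strongly approximately transitive \cite{Jaworski}, if $\sup_{\gamma\in \Gamma}m(\gamma A)=1$ whenever $m(A)>0$.

For the next three lemmas, let $\Gamma\act Z$ be minimal and not multi-sensitive. Let a compact metrizable group $L$ act continuously on $Z$ on the right, commuting with $\Gamma$. Fix an $L$-invariant metric on $Z$, and an $L$-invariant $\Gamma$-quasi-invariant $m\in \sM(Z)$ whose image on $Z/L$ is contractive. By minimality $m$ has full support. The group $L$ will be trivial until Section~\ref{S-minimal}.

For $h\in L^\infty(Z, m)$ and $\delta>0$, let $\osc_\delta h(z)$ be the difference between the essential supremum and the essential infimum of $h$ on the open ball $N_\delta(z)$. Put
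$$ \omega_\delta(h)=\sup_{\gamma\in \Gamma}\int \osc_\delta (h\circ \gamma)\, dm, \qquad \cA(Z)=\{h\in L^\infty(Z, m): \lim_{\delta\to 0}\omega_\delta(h)=0\}.$$
Each $\omega_\delta$ is a $\Gamma$-invariant seminorm satisfying
$$\omega_\delta(h)\le 2\|h\|_\infty, \qquad \omega_\delta(hh')\le \|h\|_\infty\omega_\delta(h')+\|h'\|_\infty\omega_\delta(h).$$
Hence $\cA(Z)$ is a $\Gamma$-invariant closed subalgebra. In particular it is stable under $h\mapsto h^+=\max(h, 0)$.

Call a bounded family of functions {\it uniform} if $\omega_\delta\to 0$ uniformly on it. Products of two uniform families are uniform. By Fatou's lemma, $\omega_\delta$ is lower semicontinuous for convergence in measure. Therefore {\it the closed convex hull, in measure, of a uniform family is uniform}. This applies to the $\Gamma$-orbit of any element of $\cA(Z)$.

\begin{lemma} \label{L-Riemann}
One has $C(Z)\subseteq \cA(Z)$.
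\end{lemma}
\begin{proof}
Fix $\varepsilon>0$, and consider the $L$-invariant open sets
$$D(\gamma, \delta)=\{z\in Z: \diam (\gamma N_\delta(z))>\varepsilon\}.$$
It suffices to show that $\sup_\gamma m(D(\gamma, \delta))\to 0$ as $\delta\to 0$. Otherwise there are $c>0$, $\gamma_n\in \Gamma$ and $\delta_n\to 0$ such that $D_n=D(\gamma_n, \delta_n)$ has measure at least $c$. We may assume that the closures of the $D_n$ converge in the Hausdorff metric to a closed $L$-invariant set $D$. Then $m(D)\ge c$.

Take nonempty open sets $O_1, \dots, O_r$ such that every element of $\Gamma$ maps one of them to a set of diameter at most $\varepsilon$. By contractivity there is a $\gamma$ such that $\gamma D$ meets every $O_j$. For large $n$, each $\gamma^{-1}O_j$ then contains a ball $N_{\delta_n}(z)$ with $z\in D_n$. So $\diam(\gamma_n\gamma^{-1}O_j)>\varepsilon$ for all $j$, a contradiction.
\end{proof}

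\begin{lemma} \label{L-finite}
Let $\cF$ be a uniform family of $[0, 1]$-valued functions and let $t>0$. There are finitely many nonempty open subsets of $Z$ such that every $h\in \cF$ with $\int h\, dm>3t$ satisfies $h\ge t$ a.e.\ on one of them. In particular, $C(Z)$ is order dense in $\cA(Z)$.
\end{lemma}
\begin{proof}
Choose $\delta$ with $\omega_\delta<t^2$ on $\cF$, and a finite cover of $Z$ by nonempty open sets of diameter less than $\delta$. For $h$ as in the statement,
$$m\{h>2t\}>t>m\{\osc_\delta h\ge t\}.$$
For a.e.\ $z$, the value $h(z)$ is at most the essential supremum of $h$ on $N_\delta(z)$. Hence $h\ge t$ a.e.\ on some ball $N_\delta(z)$, and this ball contains a member of the cover.
\end{proof}

\begin{lemma} \label{L-spectrum}
Let $\cC$ be a separable $\Gamma$-invariant subalgebra of $\cA(Z)$. Its spectrum is a factor of an almost one-to-one extension of $Z$. If $\cC$ is order dense in $\cA(Z)$, then its spectrum is almost conjugate to $Z$.
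\end{lemma}
\begin{proof}
Let $W$ be the spectrum of the algebra generated by $\cC$ and $C(Z)$. By Lemmas~\ref{L-Riemann} and \ref{L-finite}, $C(Z)$ is order dense in $C(W)$. In the second case so is $\cC$.
\end{proof}

The next lemma is our source of continuous actions.

\begin{lemma} \label{L-smooth}
Let a locally compact second countable group $H$ act by nonsingular transformations on a standard probability space $\Omega$, the induced action on $L^0(\Omega, \Rb)$ being continuous. Let $\cA$ be a subalgebra of $L^\infty(\Omega)$, and let $\cF\subseteq \cA$ be a countable order dense set of nonzero nonnegative functions. Assume that for each $u\in \cF$ the closed convex hull in measure of $Hu$ lies in $\cA$. Then $\cA$ has a separable $H$-invariant order dense subalgebra on which $H$ acts norm continuously.
\end{lemma}
\begin{proof}
Let $u\in \cF$. For each $s\in H$ the function $s^{-1}u\in \cA$ dominates a member of $\cF$. Thus the closed sets $\{s\in H: sv\le u\}$, for $v\in \cF$, cover $H$. By the Baire theorem we can fix $v$ for which this set has nonempty interior. Take a nonnegative $\chi\in C_c(H)$ supported in it, with integral $1$ for a left Haar measure, and put
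$$\bar{u}=\int_H \chi(s)\, sv\, ds.$$
Then $0\le \bar{u}\le u$ and $\bar{u}\neq 0$. Moreover $\|s\bar{u}-\bar{u}\|_\infty\le \|v\|_\infty\|s\chi-\chi\|_1$, and $H\bar{u}$ lies in the closed convex hull of $Hv$, hence in $\cA$. The algebra generated by the orbits $H\bar{u}$, for $u\in \cF$, has the required properties.
\end{proof}

\section{Poisson boundaries} \label{S-Poisson}

From here on, $\Gamma$ is an irreducible lattice in $G=G_1\times G_2$. We view each $G_i$ as a subgroup of $G$, and write $g_i$ for the components of $g\in G$.

Fix a symmetric, absolutely continuous probability measure $\mu_i$ on $G_i$ with full support. Let $(B_i, \nu_i)$ be its Poisson boundary, and put $(B, \nu)=(B_1\times B_2, \nu_1\times \nu_2)$. We need the following standard properties; see \cite{BS, Zimmer78} and \cite[Section 4.3]{Zimmer84}.
\begin{enumerate}
\item[(P1)] The measure $\nu_i$ is $G_i$-quasi-invariant and $\mu_i*\nu_i=\nu_i$. The action of $G$ on $L^0(B, X)$ is jointly continuous.
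\item[(P2)] Let $(w_k)$ be the right $\mu_i$-random walk on $G_i$. There is a $B_i$-valued random variable $w_\infty$ with law $\nu_i$ such that, for each $h\in L^\infty(B_i)$, almost surely $\int h(w_kb)\, d\nu_i(b)\to h(w_\infty)$.
\item[(P3)] The action $\Gamma\act B$ is amenable. Hence for every action $\Gamma\act X$ there is a measurable $\Gamma$-equivariant map $B\to \sM(X)$.
\end{enumerate}

Let $h\in L^0(B, X)$ with $X$ compact metric, and let $(w_k)$ be the walk on $G_2$. Apply (P2) to the distances from $h(\cdot, b_2)$ to the members of a countable dense subset of $L^0(B_1, X)$. We find that, almost surely,
\begin{equation} \label{E-martingale}
h(b_1, w_kb_2)\longrightarrow h(b_1, w_\infty) \quad \text{in measure on } B.
\end{equation}

\begin{lemma} \label{L-return}
Let $(t_k)$ be a sequence in $G$. For a.e.\ $x\in G$ there are $\gamma_k\in \Gamma$ such that $(\gamma_kxt_k)$ has a convergent subsequence.
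\end{lemma}
\begin{proof}
The space $\Gamma\backslash G$ has an invariant probability measure. If a compact set $C\subseteq \Gamma\backslash G$ has measure at least $1-\varepsilon$, then so does $\limsup_k Ct_k^{-1}$.
\end{proof}

For $h\in L^\infty(B)$, denote by $[h]$ the closure in measure of $\{h\circ \gamma: \gamma\in \Gamma\}$. The next lemma is the mechanism behind the factor theorems of \cite{Margulis, BS}.

\begin{lemma} \label{L-slice}
Let $h\in L^\infty(B)$. For a.e.\ $b_2'\in B_2$, the function $(b_1, b_2)\mapsto h(b_1, b_2')$ belongs to $[h]$. The same holds with the factors interchanged. Consequently $\nu$ is contractive.
\end{lemma}
\begin{proof}
Let $(w_k)$ be the walk on $G_2$. By Lemma~\ref{L-return} and Fubini's theorem we can fix $x\in G$ with the following property: almost surely there are $\gamma_k\in \Gamma$ such that $s_k=\gamma_kxw_k$ converges along a subsequence. We have
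$$h\circ \gamma_k^{-1}=(h\circ x\circ w_k)\circ s_k^{-1}.$$
By \eqref{E-martingale} for $h\circ x$ and by (P1), this converges along the subsequence to $(b_1, b_2)\mapsto h(gb_1, x_2w_\infty)$ for some $g\in G_1$. The set $[h]$ is closed and $\Gamma$-invariant, and $\Gamma$ projects densely to $G_1$. Hence $(b_1, b_2)\mapsto h(b_1, x_2w_\infty)$ also lies in $[h]$. Since the law of $x_2w_\infty$ is equivalent to $\nu_2$, the first assertion follows. The second is symmetric.

If $\nu(A)>0$, then freezing the two variables in turn gives $1\in [1_A]$. This is contractivity.
\end{proof}

\begin{lemma} \label{L-Dirac}
If $\Gamma\act Y$ is a boundary which is not multi-sensitive, then there is a measurable $\Gamma$-equivariant map $\varphi: B\to Y$.
\end{lemma}
\begin{proof}
Take $\xi: B\to \sM(Y)$ as in (P3). It suffices to show that each $\zeta$ in the essential range of $\xi$ is a point mass. By contractivity there are $\gamma_n\in \Gamma$ such that $\gamma_n\xi(b)=\xi(\gamma_nb)\to \zeta$ for a.e.\ $b$. The set $C=\{\eta\in \sM(Y): \gamma_n\eta\to \zeta\}$ therefore has the essential range of $\xi$ in its closure. This range is closed and invariant, so it contains every point mass.

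Let $\varepsilon>0$. There is a nonempty open set $O$ with $\diam(\gamma_nO)\le \varepsilon$ for infinitely many $n$. Choose $\eta\in C$ with $\eta(O)>1-\varepsilon$. Passing to a Hausdorff limit of the closures of these sets $\gamma_nO$, we see that $\zeta$ gives mass at least $1-\varepsilon$ to a set of diameter at most $\varepsilon$. Thus $\zeta$ is a point mass.
\end{proof}

\section{Strongly proximal actions} \label{S-boundary}

Fix a boundary $\Gamma\act Y$ which is not multi-sensitive, and a map $\varphi$ as in Lemma~\ref{L-Dirac}. The measure $m=\varphi_*\nu$ is contractive, so Section~\ref{S-oscillation} applies with $Z=Y$ and $L$ trivial. Through $\varphi$ we regard subsets of $Y$ as subsets of $B$, and $L^\infty(Y, m)$ as a subalgebra of $L^\infty(B)$. This subalgebra is closed under bounded convergence in measure. Put
$$\cA_i=\cA(Y)\cap L^\infty(B_i).$$
For $u\in \cA_i$, density of the projection of $\Gamma$ gives $G_iu\subseteq [u]$. Therefore
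\begin{equation} \label{E-orbit}
G_iu \text{ is uniform, and its closed convex hull in measure lies in } \cA_i.
\end{equation}

Let $u\in \cA_i$ be nonzero with $0\le u\le 1$. We say that a measurable set $A\subseteq B$ {\it controls} $u$ if $vu=0$ for every $v\in \cA_i$ vanishing a.e.\ on $A$. Applying this to $(t-v)^+$, we get for $v\in \cA_i$ and $t\ge 0$:
\begin{equation} \label{E-control}
v\ge 0 \ \text{ and } \ v\ge t \text{ a.e.\ on } A \quad \Longrightarrow \quad v\ge tu.
\end{equation}

\begin{lemma} \label{L-control}
Let $a\in \cA_i$ be nonzero and nonnegative. If measurable sets $A_1, \dots, A_r$ cover $\{a>0\}$ up to a null set, then one of them controls some element of $\cA_i$.
\end{lemma}
\begin{proof}
Suppose not, and put $a_0=a$. Given a nonzero $a_{j-1}\ge 0$ in $\cA_i$, the set $A_j$ does not control $a_{j-1}/\|a_{j-1}\|_\infty$. So there is a $v_j\in \cA_i$ vanishing a.e.\ on $A_j$ with $a_j:=a_{j-1}v_j^2\neq 0$. But $a_r=av_1^2\cdots v_r^2$ vanishes a.e., a contradiction.
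\end{proof}

\begin{lemma} \label{L-countable}
Every nonempty open set $O\subseteq Y$ controls some $u_{i, O}\in \cA_i$. The algebra $\cA_i$ has a countable order dense subset $\cF_i$ of nonzero nonnegative functions.
\end{lemma}
\begin{proof}
By minimality, finitely many translates of $O$ cover $Y$. One of them controls an element of $\cA_i$, by Lemma~\ref{L-control} with $a=1$. Since $\cA_i$ is $\Gamma$-invariant, so does $O$.

Let $\cF_i$ consist of the functions $tu_{i, O}$, with $t>0$ rational and $O$ in a countable base. It is order dense by Lemma~\ref{L-finite} and \eqref{E-control}.
\end{proof}

The key step is that $\cA_1$ and $\cA_2$ together see the topology of $Y$. The argument is in the spirit of Kempisty's theorem on separately quasicontinuous functions \cite{Kempisty}.

\begin{lemma} \label{L-product}
The products $u_1u_2$ with $u_i\in \cF_i$ are order dense in $\cA(Y)$.
\end{lemma}
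\begin{proof}
Let $h\in \cA(Y)$ be nonzero with $0\le h\le 1$. The family $[h]$ is uniform. By Lemma~\ref{L-slice}, almost all the functions $h(\cdot, b_2)$ lie in $[h]\cap \cA_1$, and almost all the functions $h(b_1, \cdot)$ lie in $[h]\cap \cA_2$. The average
$$a(b_2)=\int h(b_1, b_2)\, d\nu_1(b_1)$$
is in the closed convex hull of the latter functions, so $a\in \cA_2$. Choose $t>0$ with $(a-3t)^+\neq 0$.

Apply Lemma~\ref{L-finite} to $[h]$ and $t$, obtaining open sets $O_1, \dots, O_r$. Put
$$A_j=\{b_2\in B_2: h(\cdot, b_2)\ge tu_{1, O_j} \text{ a.e.}\}.$$
By \eqref{E-control}, these sets cover $\{a>3t\}$ up to a null set. By Lemma~\ref{L-control}, some $B_1\times A_j$ controls an element $u\in \cA_2$.

By Fubini's theorem, for a.e.\ $b_1$ the function $h(b_1, \cdot)\in \cA_2$ is at least $tu_{1, O_j}(b_1)$ a.e.\ on $A_j$. A second use of \eqref{E-control} gives
$$h(b_1, b_2)\ge tu_{1, O_j}(b_1)\,u(b_2) \quad \text{for a.e. } (b_1, b_2).$$
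Finally, $tu_{1, O_j}$ and $u$ dominate members of $\cF_1$ and $\cF_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
By \eqref{E-orbit} and Lemmas~\ref{L-countable} and \ref{L-smooth}, $\cA_i$ has a separable $G_i$-invariant order dense subalgebra $\cC_i$ on which $G_i$ acts norm continuously. Its spectrum $Y_i$ is a compact metrizable space with a continuous $G_i$-action.

A product of nonzero functions of $b_1$ and of $b_2$ is nonzero. Hence the algebra generated by $\cC_1$ and $\cC_2$ is $C(Y_1\times Y_2)$. It is order dense in $\cA(Y)$ by Lemma~\ref{L-product}. By Lemma~\ref{L-spectrum}, $Y_1\times Y_2$ is almost conjugate to $Y$. In particular each $Y_i$ is a boundary for $\Gamma$, and so for $G_i$.
\end{proof}

\begin{remark} \label{R-split}
One cannot replace almost conjugacy by conjugacy. Consider the irreducible lattice $\Gamma=\SL_2(\Zb[1/p])$ in $\SL_2(\Rb)\times \SL_2(\Qb_p)$. Let $Y$ be the real projective line with every rational point split in two. This is a boundary, and it is tame by Helly's selection theorem. As $Y$ is a Cantor set, $\SL_2(\Rb)$ would act trivially in any continuous extension of the action. Then $\SL_2(\Zb)$ would act equicontinuously on $Y$, which is false.
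\end{remark}

\section{Homogeneous spaces and commensurators} \label{S-homogeneous}

We now derive the two corollaries. The first amounts to a factor theorem of the type in \cite{Dani, HLB} which allows almost one-to-one extensions.

\begin{proof}[Proof of Corollary~\ref{C-homogeneous}]
Take $Y_i$ from Theorem~\ref{T-main}, with almost one-to-one maps $\alpha: Y^*\to Y$ and $\beta: Y^*\to Y_1\times Y_2$. The group $P_i$ fixes a measure on $Y_i$. The $G_i$-orbit of this measure is compact, so the measure is the point mass at some $o_i$, and $G_io_i=Y_i$. Put $o=(o_1, o_2)$ and
$$W_g=\alpha(\beta^{-1}(go)), \qquad W=\{(g, y)\in G\times Y: y\in W_g\}.$$
The set $W$ is closed. Since $g\mapsto go$ is open and $\beta$ is almost one-to-one, every nonempty relatively open subset of $W$ contains some $\{g\}\times W_g$. Let
$$Q_i=\{q\in G_i: W_{gq}=W_g \text{ for all } g\in G\}.$$
This is a closed subgroup containing the stabilizer of $o_i$, and hence $P_i$. For $q\in G_i$ we have
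\begin{equation} \label{E-criterion}
W_g\cap W_{gq}\neq \emptyset \text{ for all } g\in G \quad \Longrightarrow \quad q\in Q_i.
\end{equation}
Indeed, the closed set $\{(g, y)\in W: y\in W_{gq}\}$ meets every $\{g\}\times W_g$, so it equals $W$. The same holds for $q^{-1}$.

Suppose that $W_g\cap W_{g'}\neq \emptyset$. We claim that $g^{-1}g'\in Q_1\times Q_2$. The pair $(go, g'o)$ belongs to the closed $\Gamma$-invariant relation
$$R=\{(\beta(w), \beta(w')): \alpha(w)=\alpha(w')\}.$$
Apply strong proximality to a quasi-invariant measure on the homogeneous space $Y_2$. We get $t_k\in G_2$ with $t_ky\to o_2$ for a.e.\ $y\in Y_2$. Since $\Gamma$ is countable, a.e.\ $x\in G$ satisfies
$$t_kx^{-1}\gamma y\to o_2 \quad \text{for all } \gamma\in \Gamma \text{ and } y\in \{g_2o_2, g_2'o_2\}.$$
By Lemma~\ref{L-return}, we can choose such an $x$ and pass to a subsequence so that $s_kt_kx^{-1}\in \Gamma$ for some convergent sequence $(s_k)$ in $G$. Apply the elements $s_kt_kx^{-1}\gamma$ to $(go, g'o)$ and let $k\to \infty$. We obtain $a\in G_1$ and $y_\infty\in Y_2$, independent of $\gamma$, such that $(a\gamma_1, y_\infty)$ belongs to
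$$S=\{(s, y)\in G_1\times Y_2: ((sg_1o_1, y), (sg_1'o_1, y))\in R\}$$
for all $\gamma\in \Gamma$. The set $S$ is closed, so it contains $G_1\times \{y_\infty\}$. It is also $\Gamma$-invariant, so it equals $G_1\times Y_2$. By \eqref{E-criterion} we get $g_1^{-1}g_1'\in Q_1$. The claim follows by symmetry.

Thus the map $Y^*\to Y_1\times Y_2\to G_1/Q_1\times G_2/Q_2$ factors through $\alpha$. The fibers of the resulting factor map on $Y$ are the sets $W_g$, and some of these are singletons.
\end{proof}

\begin{remark} \label{R-examples}
Let $G_i$ be a closed group of automorphisms of a locally finite tree $T_i$, acting $2$-transitively on $\partial T_i$, as for the simple lattices of \cite{BM}. The stabilizer of an end is amenable, cocompact and maximal. Hence $G_i/Q_i$ is a point or $\partial T_i$.

For a global field $k$, the group $\SL_d(k)$ is a lattice in $\SL_d$ of the adeles. Splitting off one place makes it irreducible, by strong approximation. The upper triangular subgroup is amenable and cocompact. A closed subgroup $Q$ containing it meets each $\SL_d(k_v)$ in a parabolic subgroup $Q_v$. Since $Q_v$ is its own normalizer, it is also the projection of $Q$. The quotient by $Q$ is therefore $\prod_v\SL_d(k_v)/Q_v$.
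\end{remark}

\begin{proof}[Proof of Corollary~\ref{C-commensurator}]
Let $G_2$ be the closure of the image of $\Gamma$ in the permutation group of $\Gamma/\Lambda$. It is locally compact and second countable, and the stabilizer $U$ of the coset $\Lambda$ is compact and open. For the diagonal embedding of $\Gamma$ we have $\Gamma\cap (G_1\times U)=\Lambda$ and $\Gamma(G_1\times U)=G_1\times G_2$. So $\Gamma$ is an irreducible lattice in $G_1\times G_2$.

Apply Theorem~\ref{T-main} to the given action $\Gamma\act Y$, and let $Y^*$ be the common extension. Since $C(Y)$ is order dense in $C(Y^*)$, the action $\Lambda\act Y^*$ is a boundary. Hence so is $\Lambda\act Y_2$. But $\Lambda$ acts on $Y_2$ through the compact group $U$, so $Y_2$ is a point.
\end{proof}

\section{General minimal actions} \label{S-minimal}

It remains to prove Theorem~\ref{T-minimal}, whose hypotheses we now assume. We begin with a variant of Glasner's theorem \cite{Glasner18}, valid for any countable group. We include a proof because we need the group extension itself to be tame.

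\begin{lemma} \label{L-group}
There are a tame minimal action $\Gamma\act Z$ and a free continuous right action of a compact metrizable group $L$ on $Z$, commuting with $\Gamma$, such that $Y=Z/L$ is a boundary and $X$ is a factor of an almost one-to-one extension of $Z$.
\end{lemma}
\begin{proof}
The affine action $\Gamma\act \sM(X)$ contains a boundary $Y$ \cite[Chapter III]{Glasner76}. Fix $\eta\in Y$. Let $Z$ be the closure of $\Gamma$ in $L^0((X, \eta), X)$, with the metric $\int d(z(x), z'(x))\, d\eta(x)$ and with $\Gamma$ acting by composition on the left.

By tameness $Z$ is compact, and each of its elements is represented by a pointwise limit of a sequence in $\Gamma$. If $\gamma_n\to p$ pointwise on $X$, then $\gamma_nz\to p\circ z$ for all $z\in Z$. Thus $\Gamma\act Z$ is tame. The formula $\pi(z)=z_*\eta$ defines a factor map $Z\to Y$.

Put $L=\pi^{-1}(\eta)$. For $l\in L$, the map $z\mapsto zl=z\circ l$ is an isometry of $Z$ into itself. This right action is jointly continuous, since $l\mapsto zl$ is a uniform limit of maps $l\mapsto \gamma l$. An isometry of a compact metric space into itself is onto, so each element of the monoid $L$ has a left inverse. Hence $L$ is a compact group.

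Let $z\in Z$. By minimality of $Y$, there is a pointwise limit $q$ of a sequence in $\Gamma$ with $q_*\pi(z)=\eta$. Then $q\circ z\in L$, which shows that the stabilizer of $z$ in $L$ is trivial. Let $l$ be the inverse of $q\circ z$. Then $\id=l\circ q\circ z$ lies in the orbit closure of $z$, so $Z$ is minimal. Also $z\circ l\circ q$ is the identity $\pi(z)$-a.e. So if $\pi(z')=\pi(z)$, then $z'=z\circ l\circ (q\circ z')\in zL$. Thus $Z/L=Y$.

Consider the Borel set of pairs $(z, x)\in Z\times {\rm supp}\,\eta$ such that $z$ has an $\eta$-essential limit at $x$. For each $z$ it contains a residual set of $x$, because $z$ has a representative of Baire class one. By the Kuratowski--Ulam theorem we can fix $x$ such that this limit $e(z)$ exists for a residual set of $z$. The map $e$ is Borel and equivariant, so it is continuous on an invariant dense $G_\delta$ set. The closure of its graph over this set is an almost one-to-one extension of $Z$, and it projects onto $X$.
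\end{proof}

Fix such $Z$, $L$ and $\pi: Z\to Y$, and a bi-invariant metric on $L$. The boundary $Y$ is tame, and we use for it the notation of Section~\ref{S-boundary}. Let $m$ now denote the $L$-invariant lift of $\varphi_*\nu$ to $Z$. Then Section~\ref{S-oscillation} applies to $Z$. If $Y$ carries the quotient metric, the seminorms $\omega_\delta$ for $Y$ and $Z$ agree on $L$-invariant functions. So $\cA(Y)$ consists of the $L$-invariant elements of $\cA(Z)$.

Let $E$ be the closure of $\Gamma$ in $L^0((Z, m), Z)$, which is compact by tameness. Let $\Theta\subseteq L^0((Z, m), L)$ consist of the $L$-equivariant maps $\theta: Z\to L$ such that $z\mapsto z_0\theta(z)$ belongs to $E$ for some $z_0\in Z$. The group $\Gamma$ acts on $\Theta$ by $\gamma\theta=\theta\circ \gamma^{-1}$, and $L$ acts by left multiplication. These actions commute.

\begin{lemma} \label{L-Theta}
The set $\Theta$ is nonempty and compact. For each $v\in C(L)$ the family $\{v\circ \theta: \theta\in \Theta\}$ is uniform.
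\end{lemma}
\begin{proof}
Take $\gamma_n$ such that $\gamma_n\pi_*m$ tends to a point mass and $\gamma_n$ converges pointwise on $Z$. The limit is $L$-equivariant and takes almost all of its values in one fiber $z_0L$. So $\Theta\neq \emptyset$.

Suppose that $z_n\theta_n\to p$ in $E$ and $z_n\to z_0$. Since the metric is $L$-invariant, $z_0\theta_n\to p$. As $l\mapsto z_0l$ is an embedding, $\theta_n$ converges to an element of $\Theta$. This proves compactness.

Given $z_0$, choose $f\in C(Z)$ with $f(z_0l)=v(l)$ for all $l\in L$. For $\varepsilon>0$ and $z$ near $z_0$, we have $|f(zl)-v(l)|<\varepsilon$ for all $l$. Hence each $v\circ \theta$ is within $\varepsilon$ of a function $f\circ p$, with $p\in E$ and $f$ in a fixed finite subset of $C(Z)$. These functions form a uniform family by Lemma~\ref{L-Riemann}.
\end{proof}

For $\theta, \theta'\in \Theta$ the pointwise quotient $\theta'\theta^{-1}$ is $L$-invariant. We regard it as a function on $Y$, and hence on $B$.

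\begin{lemma} \label{L-square}
There is a nonempty compact set $\Theta_0\subseteq \Theta$, invariant under $\Gamma$ and $L$, with the following property. For all $\theta, \theta'\in \Theta_0$ there is a $\theta''\in \Theta_0$ such that $\theta''\theta^{-1}$ depends only on $b_1$ and $\theta''(\theta')^{-1}$ depends only on $b_2$.
\end{lemma}
\begin{proof}
By (P3) there is an equivariant map $\xi: B\to \sM(\Theta)$. After averaging, we may assume that its values are $L$-invariant. For $g\in G$, define a measure $\lambda_g$ and a function $V_g$ on $\Theta^2$ by
\begin{align*}
\lambda_g&=\iiint \xi(g_1b_1, g_2b_2)\times \xi(g_1b_1', g_2b_2)\, d\nu_1(b_1)\, d\nu_1(b_1')\, d\nu_2(b_2),\\
V_g(\theta, \theta')&=\iiint d\big(\kappa(g_1b_1, g_2b_2), \kappa(g_1b_1, g_2b_2')\big)\, d\nu_1(b_1)\, d\nu_2(b_2)\, d\nu_2(b_2'),
\end{align*}
where $\kappa=\theta'\theta^{-1}$. Then $\lambda_{\gamma g}(V_{\gamma g'})=\lambda_g(V_{g'})$ for $\gamma\in \Gamma$. By (P1) we have $\lambda_g=\int \lambda_{gw}\, d\mu_2^{*k}(w)$ for every $k$. The invariance of the measure on $\Gamma\backslash G$ and the symmetry of $\mu_2$ now give
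$$\int_{\Gamma\backslash G}\lambda_g(V_g)\, dg=\int_{\Gamma\backslash G}\int\lambda_{gw}(V_g)\, d\mu_2^{*k}(w)\, dg=\int_{\Gamma\backslash G}\int\lambda_g(V_{gw})\, d\mu_2^{*k}(w)\, dg.$$
By \eqref{E-martingale} for $\kappa\circ g$, we have $V_{gw_k}(\theta, \theta')\to 0$ almost surely, for all fixed $g, \theta, \theta'$. So the right side tends to $0$ by dominated convergence, and $\lambda_g(V_g)=0$ for some $g$.

Now $V_g(\theta, \theta')=0$ means that $\theta'\theta^{-1}$ depends only on the first coordinate. Since the $\nu_i$ are quasi-invariant, this holds for a.e.\ $(b_1, b_1', b_2)$ and $\xi(b_1, b_2)\times \xi(b_1', b_2)$-a.e.\ $(\theta, \theta')$. The symmetric statement holds with the factors interchanged.

Let $\Theta_0$ be the support of $\lambda=\int \xi\, d\nu$. It is invariant under $\Gamma$ and $L$. Choose $b, b'\in B$ independently with law $\nu$. Then choose $\theta, \theta', \theta''$ independently with laws $\xi(b)$, $\xi(b')$, $\xi(b_1', b_2)$. Almost surely they lie in $\Theta_0$ and are related as in the statement. The pair $(\theta, \theta')$ has law $\lambda\times \lambda$. By compactness the set of pairs admitting a suitable $\theta''$ is closed, so it is all of $\Theta_0^2$.
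\end{proof}

Fix $\theta_0\in \Theta_0$. The map $(\pi, \theta_0)$ identifies $(Z, m)$ measurably with $Y\times L$. Thus $L^\infty(Z, m)$ becomes a subalgebra of $L^\infty(B\times L)$, where $\Gamma$ acts on $B\times L$ by
$$\gamma(b, l)=(\gamma b, c_\gamma(b)l), \qquad c_\gamma=(\theta_0\circ \gamma)\theta_0^{-1}.$$
Put $\cK=\{\theta\theta_0^{-1}: \theta\in \Theta_0\}\subseteq L^0(B, L)$. This set is compact and contains the constant map $1$. It is invariant under left multiplication by $L$ and under the maps $\kappa\mapsto (\kappa\circ \gamma)c_\gamma$. In particular $c_\gamma\in \cK$.

By the {\it increments} of $\kappa\in L^0(B, L)$ we mean the essential values of $(b, b')\mapsto \kappa(b)^{-1}\kappa(b')$. Let $L_i$ be the closed subgroup of $L$ generated by the increments of those $\kappa\in \cK$ which depend only on $b_i$. Let $\cK_i$ be the compact set of such $\kappa$ with values in $L_i$. The elements of $\cK$ depending only on $b_i$ then form the set $L\cK_i$.

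\begin{lemma} \label{L-split}
The groups $L_1$ and $L_2$ commute, and $\cK=L\cK_1\cK_2$.
\end{lemma}
\begin{proof}
Let $\kappa_i\in \cK_i$. By Lemma~\ref{L-square} there is a $\kappa\in \cK$ with
\begin{equation} \label{E-two}
\kappa=f_1\kappa_2=f_2\kappa_1,
\end{equation}
where $f_i$ depends only on $b_i$. Compute $\kappa(b_1, b_2)^{-1}\kappa(b_1', b_2')$ by passing through $(b_1', b_2)$, and again by passing through $(b_1, b_2')$. We get the product of $\kappa_1(b_1)^{-1}\kappa_1(b_1')$ and $\kappa_2(b_2)^{-1}\kappa_2(b_2')$ in the two possible orders. Hence $L_1$ and $L_2$ commute.

Now \eqref{E-two} gives $\kappa(\kappa_1\kappa_2)^{-1}=f_1\kappa_1^{-1}=f_2\kappa_2^{-1}$, and this function must be constant. So $\kappa\in L\kappa_1\kappa_2$, which proves $L\cK_1\cK_2\subseteq \cK$. Conversely, let $\kappa\in \cK$. Lemma~\ref{L-square}, applied to the pairs corresponding to $(1, \kappa)$ and $(\kappa, 1)$, shows that \eqref{E-two} holds for some $\kappa_i\in \cK_i$. Thus $\kappa\in L\cK_1\cK_2$.
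\end{proof}

The pairs $(g, f)\in G\times L^0(B, L)$ form a Polish group under
$$(g, f)(g', f')=(gg', (f\circ g')f').$$
It acts on $B\times L$ by $(g, f)(b, l)=(gb, f(b)l)$, and the induced action on $L^0(B\times L, \Rb)$ is continuous. It also acts continuously on $L^0(B, L)$, on the right, by $\kappa\cdot (g, f)=(\kappa\circ g)f$.

Let $H$ be the stabilizer of $\cK$. It is a closed subgroup, and it lies in $G\times \cK$ because $1\in \cK$. So $H$ is locally compact and second countable, and its projection to $G$ has compact kernel. The map $\gamma\mapsto (\gamma, c_\gamma)$ is a homomorphism $\Gamma\to H$.

\begin{lemma} \label{L-onto}
The projection $H\to G$ is surjective.
\end{lemma}
\begin{proof}
Write $c_\gamma=l_\gamma c_{\gamma, 1}c_{\gamma, 2}$ with $l_\gamma\in L$ and $c_{\gamma, i}\in \cK_i$. For $\kappa\in \cK_1$ we have $(\kappa\circ \gamma)c_\gamma\in L\cK_1\cK_2$. Freeze $b_2$ at a typical point. Since $L_1$ and $L_2$ commute, we get
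\begin{equation} \label{E-first}
(\kappa\circ \gamma)\,l_\gamma c_{\gamma, 1}\in L\cK_1.
\end{equation}
Taking increments gives $l_\gamma^{-1}L_1l_\gamma\subseteq L_1$, and equality holds because $L$ is compact. Likewise $l_\gamma$ normalizes $L_2$. Let $N$ be the intersection of the normalizers of $L_1$ and $L_2$. Then $\tau(\gamma)=l_\gamma L_1L_2$ defines a homomorphism $\Gamma\to N/L_1L_2$. Let $K$ be the closure of its image.

Let $\Delta$ be the closure of $\{(\gamma_1, \tau(\gamma)): \gamma\in \Gamma\}$ in $G_1\times K$. It projects onto $G_1$, and $\Delta\cap K$ is normal in $K$. Thus $\Delta$ defines a homomorphism from $G_1$ to the compact group $K/(\Delta\cap K)$. This homomorphism has closed graph, so it is continuous, and hence trivial by hypothesis. Therefore $G_1\times \{1\}\subseteq \Delta$.

Let $g\in G_1$. We can now choose a sequence of elements $\gamma\in \Gamma$ along which $\gamma_1\to g$, $l_\gamma\to l_1l_2$ and $c_{\gamma, 1}\to c$, for some $l_i\in L_i$ and $c\in \cK_1$. Put $f=l_1c$. Passing to the limit in \eqref{E-first} gives $l_2(\kappa\circ g)f\in L\cK_1$. So $(\kappa\circ g)f\in \cK_1$ for all $\kappa\in \cK_1$. Since $f$ commutes with $L_2$, Lemma~\ref{L-split} yields $\cK\cdot (g, f)\subseteq \cK$.

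In the same way $\cK\cdot (g^{-1}, f')\subseteq \cK$ for some $f'$. The product $(g^{-1}, f')(g, f)$ acts on $L^0(B, L)$ by a right multiplication, which is an isometry. It therefore maps the compact set $\cK$ onto itself. It follows that $\cK\cdot (g, f)=\cK$. Hence the image of $H$ contains $G_1$, and by symmetry $G_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-minimal}]
Let $H\times L$ act on $B\times L$, with the second factor acting by right translations. Let $\cF$ consist of the functions $u_1(b_1)u_2(b_2)v(l)$, where $u_i\in \cF_i$ and $v$ runs through a countable order dense set of nonzero nonnegative functions in $C(L)$. We verify the hypotheses of Lemma~\ref{L-smooth} for $\cF$ and $\cA(Z)$.

Viewed on $Z$, the translates of such a function have the form
$$(u_1\circ g)\,(u_2\circ g)\,v(\theta(\cdot)l'), \qquad g\in G,\ \theta\in \Theta_0,\ l'\in L.$$
The right translates of $v$ form a compact subset of $C(L)$. So this family is uniform by \eqref{E-orbit} and Lemma~\ref{L-Theta}, and its closed convex hull in measure lies in $\cA(Z)$.

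For order density it suffices, by Lemma~\ref{L-finite}, to consider a nonzero $h\ge 0$ in $C(Z)$. In our coordinates $h(y, l)=h_l(y)$, where $h_l(\pi(z))=h(z\theta_0(z)^{-1}l)$. By the Stone--Weierstrass theorem, $h_l\circ \pi$ lies in the algebra generated by $C(Z)$ and the functions $v\circ \theta_0$ with $v\in C(L)$. Hence $h_l\in \cA(Y)$. The map $l\mapsto h_l$ is norm continuous. So there are $l_0\in L$ and $\varepsilon>0$ such that $h_l\ge (h_{l_0}-\varepsilon)^+\neq 0$ for all $l$ near $l_0$. By Lemma~\ref{L-product}, $h$ dominates a member of $\cF$.

Lemma~\ref{L-smooth} now gives a separable order dense subalgebra $\cC\subseteq \cA(Z)$ on which $H\times L$ acts norm continuously. Let $Z'$ be its spectrum. By Lemma~\ref{L-spectrum}, $Z$ and $Z'$ have a common almost one-to-one extension. Form its fiber product over $Z$ with the extension in Lemma~\ref{L-group}. A minimal subset of this fiber product is an almost one-to-one extension of $Z'$ and maps onto $X$. This proves (1).

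Finally, $C(Z'/L)$ is a separable $\Gamma$-invariant subalgebra of $\cA(Y)$. By Lemma~\ref{L-spectrum}, $Z'/L$ is a factor of an almost one-to-one extension of $Y$, and so it is a boundary. This proves (2).
\end{proof}

We leave two questions open. We do not know whether, for tame $Y$, the actions $G_i\act Y_i$ in Theorem~\ref{T-main} can always be chosen tame for $\Gamma$; in the setting of Corollary~\ref{C-homogeneous} they can, being factors of $Y$. Nor do we know whether in Theorem~\ref{T-minimal} the action $\Gamma\act X$ is itself almost conjugate to an action of a compact extension of $G$.

\end{document}
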